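\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}

\title[A linear bound for pseudo-Abelian integrals]{Pseudo-Abelian integrals: a linear bound without genericity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_1^{a_1}\cdots P_k^{a_k}e^{R/Q}$ be an arbitrary generalized Darboux first integral with real exponents and a nest of ovals. We prove that the pseudo-Abelian integral of a form of degree $n$ has at most $Cn$ isolated zeros on the whole nest, counted with multiplicity. This order of growth is attained for every nest. The constant is uniform in the unfolding which splits the exponential factor into two algebraic factors. It is also uniform in the exponents under a condition that holds in general position.
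\end{abstract}
\maketitle

\section{Introduction and main results}

Varchenko and Khovanskii \cite{V,K} proved that the number of zeros of an Abelian integral is bounded in terms of the degrees. Petrov and Khovanskii showed that it grows at most linearly with the degree $n$ of the perturbation; see \cite{BD} for an account and an explicit version. Our aim is a linear bound for Darboux integrable systems, where no Picard--Fuchs system is available.

For such systems, local finiteness near a generic polycycle was proved in \cite{BM,N}. Bobie\'nski, Marde\v{s}i\'c and Novikov \cite{BMN} extended it to the unfolding of a generic exponential factor. Other degenerations are treated in \cite{B,BMN2,Br}. These results concern a fixed $n$ and give no rate of growth. The recent preprint \cite{O} asserts that the Hilbert numbers are finite, which would imply the existential bound conjectured in \cite{N}. That bound is ineffective, and no linear estimate can come from the Hilbert numbers, which grow faster than $n^2$ \cite{CL}. We do not use \cite{O}. We know of no earlier estimate of the growth in $n$ for general Darboux integrals.

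Let $P_0=Q,P_1,\dots,P_k$ and $R$ be real polynomials in $x,y$, with all $P_j\ne0$, and put $g=R/Q$. For real $\mu=(\e,a_0,\dots,a_k)$ let
\[
\ell=\ell_\mu=\sum_{j=0}^k a_j\log P_j,\qquad
f_\mu=\ell_\mu+\frac{\log(1+\e g)}{\e},\qquad \theta_\mu=df_\mu ,
\]
where $f_\mu=\ell_\mu+g$ if $\e=0$. With $a_0=\alpha$, this is the unfolding of \cite{BMN}:
\begin{equation}\label{eq:family}
e^{f_\mu}=P_1^{a_1}\cdots P_k^{a_k}\,Q^{\alpha-1/\e}(Q+\e R)^{1/\e}.
\end{equation}
Fix $\mu_0=(0,a_0^0,\dots,a_k^0)$ and write $f=f_{\mu_0}$, $\theta=\theta_{\mu_0}$. Fix a nonsingular real oval of $\theta=0$ on which, after changing signs, all $P_j$ are positive. For $\mu$ near $\mu_0$ its deformation belongs to a maximal nest of ovals $\gamma_\mu(t)\subset\{f_\mu=t,\ M\neq0\}$, where $M=Q(Q+\e R)P_1\cdots P_k$. We study
\begin{equation}\label{eq:I}
I_\mu(t)=\int_{\gamma_\mu(t)}\omega,\qquad \omega=\eta/M,
\end{equation}
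where $\eta$ is a real polynomial one-form of degree at most $n$, $n\ge1$.

Let $X=\{P_0\cdots P_k\ne0\}\subset\C^2$. Choose a smooth projective compactification $\bar X$ such that $D=\bar X\setminus X$ has simple normal crossings and $g$ extends to a morphism $\bar X\to\mathbb P^1$. Put $E=g^{-1}(\infty)$. On $\bar X\setminus E$ the form $\theta$ is a holomorphic section of $\Omega^1(\log D)$. Let $Z$ be the zero set of this section.

\begin{definition}
The exponent $a_j$ is \emph{free} if the divisor of $P_j$ on $\bar X$ does not meet $Z$. The parameter $\mu$ is \emph{admissible} if $a_j=a_j^0$ for every exponent which is not free. There is no condition on $\e$.
\end{definition}

\begin{theorem}\label{main}
There exist $C$ and $\e_0>0$ with the following property. For every admissible $\mu$ with $|\mu-\mu_0|<\e_0$, every $n\ge 1$ and every $\eta$ of degree at most $n$, the integral $I_\mu$ has at most $Cn$ isolated zeros in its whole interval of definition, counted with multiplicity.
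\end{theorem}

Thus every generalized Darboux integral with real exponents satisfies a linear bound, whatever its singularities. The bound is always uniform in $\e$ for the family \eqref{eq:family} with $\alpha$ fixed. It is uniform in $(\e,\alpha)$ if $a_0$ is free. In contrast with \cite{BMN}, the neighborhood of $\mu_0$ does not depend on $n$.

\begin{example}
Let $a_0^0=0$, let $a_j^0\ne0$ for $j\geq1$, and let $\sum a_j^0\deg P_j\ne0$. Suppose that the curve $P_0\cdots P_kR=0$ and the line at infinity form a reduced simple normal crossing divisor in $\mathbb P^2$. Resolve the base points of $g$. On the exceptional curve over an affine base point, $g$ is a coordinate and $\theta$ restricts to $dg$. Every other component of $D$ lies in $E$ or carries a nonzero residue. Hence $Z\cap D=\emptyset$, and all exponents are free.
\end{example}

\begin{theorem}\label{lower}
For every nest of $\theta$ there is $c>0$ such that, for all large $n$, some integral $I_{\mu_0}$ with $\deg\eta\le n$ changes sign at least $cn$ times.
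\end{theorem}

\begin{remark}
The constant in Theorem~\ref{main} is not effective, and we do not prove that it can be chosen in terms of the degrees of the $P_j$ and $R$ alone. If $a_0$ is not free, we do not obtain uniformity as $\alpha\to0$. The hypotheses of \cite{BMN} concern only a neighborhood of the polycycle, and they allow this case.
\end{remark}

\section{Plan of the proof}

\subsection{Analytic continuation}
Let $\Lambda$ be the group of periods $\nu(\mu)=\frac1{2\pi i}\oint d\ell_\mu$, regarded as real functions of the admissible parameter $\mu$. Let $\tilde X\to X$ be the corresponding covering. Its deck transformation $T^\nu$ adds $2\pi i\nu(\mu)$ to $\ell_\mu$. We lift the nest to $\tilde X$ and normalize $\ell_\mu$ to be real on it.

A \emph{piece} is a continuous family of compact cycles $\delta(t)\subset\{f=t\}\subset\tilde X$, with rational coefficients and avoiding the critical points, where $t$ ranges over a closed disc. For $\mu$ near $\mu_0$ it deforms to the levels of $f_\mu$ and defines a holomorphic function $I_\delta(t)=\int_{\delta(t)}\omega$. We have
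\begin{equation}\label{eq:shift}
I_{T^\nu\delta}(t)=I_\delta(t-2\pi i\nu(\mu)).
\end{equation}
In Section~\ref{sec:transport} we continue pieces over the whole complex $t$-plane.

\subsection{Variation relations}
The cycles form finitely generated modules over the Noetherian ring $\Q[\Lambda]$. In Section~\ref{sec:var} we derive relations in these modules which govern the integrals for large $|t|$. They include global versions of the variation relations of \cite{BM,N,BMN}, and a further relation that removes the variation left over by the exponential factor.

\subsection{A doubling inequality}
The main step is the following estimate, proved in Section~\ref{sec:doubling}.

\begin{theorem}\label{doubling}
Let $\delta$ be a piece over a disc $V$, and let $V'\subset V$ be a smaller disc. There is $C$ such that
$\max_V|I_\delta|\le C^n\max_{V'}|I_\delta|$
for all admissible $\mu$ near $\mu_0$, all $n\geq 1$ and all $\eta$ of degree at most $n$.
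\end{theorem}

Inequalities of this kind were used for Abelian integrals in \cite{IY,NY}, where they come from the irreducibility of a finite-dimensional monodromy group. We argue instead with the largest submodule for which the inequality fails.

\subsection{End of the proof}
Petrov's trick \cite{P,RY}, used as in \cite{BM,N,BMN}, compares the zeros of a function with those of its variation. Doubling bounds the boundary terms by $Cn$, and so takes the place of Gabrielov's theorem. This is done in Section~\ref{sec:end}.

\section{Transport of cycles}\label{sec:transport}

From now on $\mu$ is admissible and close to $\mu_0$. How close may depend on the finitely many cycles and compact sets under consideration, but never on $\eta$ or $n$. Constants $C$ are independent of $\mu,\eta,n$. In a growth estimate $O(\cdot)$, the implied constant may depend on them.

A \emph{logarithmic field} is a smooth section of $T\bar X(-\log D)$. We measure lengths on $X$ in a Hermitian metric of this bundle. Consider the flow of a field which is bounded, together with its first derivatives, in this metric. By Gronwall's inequality, the length of a compact cycle and the inverse of its distance to $D$ in $\bar X$ grow at most exponentially in time. Also, $(1+\e g)\omega$ is holomorphic on $X$ and has poles of order at most $Cn$ on $D$. These two facts give our growth estimates.

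\subsection{Construction of the vector field}
Near $E$, the function $1/g$ is locally a monomial times a unit. So $dg/g$ is a nonvanishing logarithmic form, and a partition of unity gives a logarithmic field $\xi$ near $E$ with $dg(\xi)=g$. Choose $c_0$ with $|d\ell_\mu(\xi)|\le c_0$. Since $\theta(\xi)=g+d\ell(\xi)\neq 0$ near $E$, the set $Z$ is compact.

The residues of $\theta$ vanish on the components of $D$ that meet $Z$. Hence $f$ is locally holomorphic near $Z$ and locally constant on $Z$. It therefore has a single-valued branch near each connected component $Z_c$. If $a_j$ is free, then $P_j$ is a nonzero constant on $Z_c$. Thus all $f_\mu$ are holomorphic and single-valued near $Z_c$, and the covering is trivial there. This is the only role of admissibility.

Take a real analytic function $d_c\ge0$ vanishing exactly on $Z_c$. For $0<\rho'\ll\rho\ll1$ define the \emph{tube}
\[
N_c=\{d_c\le\rho,\ |f-f(Z_c)|\le\rho'\}.
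\]
Its \emph{horizontal boundary}, where $d_c=\rho$, misses $D$ and is transversal to the levels of $f$. By a partition of unity there is a logarithmic field $v$ on $\bar X\setminus Z$ with the following properties: $\theta(v)=1$; $v=\xi/\theta(\xi)$ near $E$; and $v$, $iv$ are tangent to the horizontal boundaries. The flow of $\zeta v$, $\zeta\in\C$, changes $f$ at the rate $\zeta$.

\subsection{Transport in strips}
Call the value of $f$ on a lift of $Z_c$ the \emph{value} of the corresponding lifted tube. These values lie on finitely many vertical lines. The lines cut $\C$ into open strips $S_0,\dots,S_m$, numbered from left to right. Put $\cH_j=H_1(f^{-1}(S_j);\Q)$, a $\Q[\Lambda]$-module.

\begin{lemma}\label{lem:strips}
\begin{enumerate}
\item[(a)] The map $f$ is a trivial fibration over each $S_j$.
\item[(b)] Each $\delta\in\cH_j$ extends to a piece around every point of $\partial S_j$ outside a closed discrete set, whose points we call singular for $\delta$.
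\item[(c)] For $\delta\in\cH_m$, the function $I_\delta$ extends to a half-plane $\re t\ge x_0$, and it is $O(e^{Cn\re t})$ in horizontal half-strips. The symmetric statement holds for $\cH_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A trajectory of $\zeta v$ can cease to exist only by approaching $Z$. This gives (a).

Transport a compact cycle along segments ending in a bounded part of $\partial S_j$. Away from $Z$ the field is bounded and the arguments of the $P_j$ change at a bounded rate. So only finitely many lifted tubes are met. The cycle reaches every endpoint which is not the value of one of these tubes. This gives (b).

For (c) use the field $v/\theta_\mu(v)$. Near $E$ it equals
\[
\frac{(g^{-1}+\e)\,\xi}{1+(g^{-1}+\e)\,d\ell(\xi)}.
\]
Outside the tubes it is thus a logarithmic field with uniform bounds, and it vanishes on $\{1+\e g=0\}$. The function $\re f_\mu$ is bounded on the tubes, so transport over $\re t\ge x_0$ avoids them. Finally, $1+\e g=e^{\e(f_\mu-\ell)}$, and $\ell$ changes at a bounded rate. Gronwall's inequality gives the estimate.
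\end{proof}

\subsection{Transport near a singular point}

\begin{lemma}\label{lem:local}
Let $t_*\in\partial S_j$, and fix finitely many classes in $\cH_j$. There exist a disc $\Delta$ centered at $t_*$, finite sets $B_\mu\subset\Delta$ of bounded cardinality which shrink to $t_*$ as $\mu\to\mu_0$, and a local system $\cV$ of finite rank over $\{(t,\mu):t\in\Delta\setminus B_\mu\}$. The elements of $\cV$ are represented by cycles of $\{f_\mu=t\}$, they include representatives of the given classes, and the following hold.
\begin{enumerate}
\item[(a)] The monodromy along polygonal loops with a fixed base point and a bounded number of vertices takes finitely many values as $\mu$ and the loop vary.
\item[(b)] If one operator is the monodromy of annuli in $\Delta\setminus B_\mu$ of arbitrarily large modulus, then its eigenvalues are roots of unity.
\item[(c)] The integrals over elements of $\cV$ are $O(|t-b|^{-Cn})$ in sectors at each $b\in B_\mu$.
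\end{enumerate}
\end{lemma}

\begin{proof}
Transport the given cycles towards $t_*$. Let $N$ be the finite union of the lifted tubes with value $t_*$ that they meet. Once $t$ is close to $t_*$, no trajectory crosses $\partial N$. We may assume that the parts of the cycles outside $N$ are finitely many arcs and loops. They reach the level $t_*$, so they extend to a continuous family for $t\in\Delta$ and $\mu$ near $\mu_0$, with ends on the horizontal boundary.

Let $F_{t,\mu}=(N\setminus D)\cap\{f_\mu=t\}$, and let $\cV$ be the first rational homology of $F_{t,\mu}$ with these arcs and loops attached. Let $B_\mu$ be the set of values of $f_\mu$ at the zeros of the logarithmic form $\theta_\mu$ in $N$. These finite sets form a subanalytic family, so their cardinality is bounded. Outside them, flows of logarithmic fields give local triviality.

(a) The pairs consisting of $\mu$ and such a loop form a bounded subanalytic set. It has finitely many components, and the monodromy is constant on each.

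(b) Each boundary circle of the central fibre has an annular neighborhood in that fibre. A holomorphic coordinate on this annulus extends to a neighborhood in $\bar X$, since a Stein submanifold has a Stein neighborhood \cite{Siu}. Use it to glue in discs, and fill in the punctures. We obtain a holomorphic family of compact curves over $\Delta\setminus B_\mu$. The monodromy permutes the boundary circles, the punctures and the components of $F_{t,\mu}$. So it suffices to consider the homology of the compact curves.

Now apply Borel's argument \cite[Lemma 4.5]{S}. The period map does not increase hyperbolic distances, so the monodromy of a long annulus moves some point of the Siegel space by a small distance. Letting the modulus tend to infinity, we see that the eigenvalues have modulus one. They are eigenvalues of an integer matrix, hence roots of unity.

(c) For fixed $\mu$ and $b$, blow up until $\{f_\mu=b\}\cup D$ has normal crossings. Then $df_\mu/(f_\mu-b)$ is a nonvanishing logarithmic form near the fibre. Transport as above gives moderate growth in sectors. The integrals are therefore finite combinations of powers and logarithms of $t-b$ with meromorphic coefficients, and it suffices to bound the exponent on the ray $t=b+r$.

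By Hardt's theorem, the subanalytic family $F_{b+r,\mu}$, with its boundary, is subanalytically trivial over each of finitely many sets of parameters $(\mu,b,r)$. Thus generators of $H_1(F_{b+r,\mu},\partial F_{b+r,\mu})$ are represented by subanalytic families of compact chains of bounded length. Their distance to $D$ is a positive subanalytic function. As $r\to0$ it is at least $c(\mu,b)r^{C}$, because a globally subanalytic family of functions has only finitely many asymptotic exponents \cite[\S5]{DM}. The poles of $\omega$ have order at most $Cn$, and (c) follows.
\end{proof}

\subsection{Transport near the exponential divisor}
Fix $K=4c_0+1$ and then a large $B$. Consider the $(\Lambda\times\Z)$-covering of $X\cap\{|g|>B\}$ on which $\ell$ and $\log g$ are defined. Let $\cH_\infty$ be its first rational homology; it is zero if $E=\emptyset$. Put $\psi_\e(t)=(e^{\e t}-1)/\e$, with $\psi_0(t)=t$. On the subset $\Omega=\{|\ell|<K\log|g|\}$ of this covering we have $|\psi_{-\e}(\ell)|\le|g|^{1/2}$. So we can define
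\begin{equation}\label{eq:u}
u=\log g+\e\ell+\log\bigl(1+\psi_{-\e}(\ell)/g\bigr).
\end{equation}
Then $1+\e e^u=(1+\e g)e^{\e\ell}$ and $e^u=\psi_\e(f_\mu)$. Thus $u$ is a first integral, and it is holomorphic across $1+\e g=0$.

\begin{lemma}\label{lem:J}
For $\kappa\in\cH_\infty$ and $y_0>0$ there is $x_0$ such that $\kappa$ is represented by a continuous family of cycles $\kappa(u)$ on the levels of \eqref{eq:u}, for $u$ in $\Pi=\{\re u\ge x_0,\ |\im u|\le y_0\}$. The function
\[
J_\kappa(u)=(1+\e e^u)\int_{\kappa(u)}\omega
\]
depends only on $\kappa$, is holomorphic on $\Pi$, and is $O(e^{Cn\re u})$.
\end{lemma}

\begin{proof}
On $\Omega$ the function
\[
du(\xi)=\frac{g+(1+\e g)\,d\ell(\xi)}{g+\psi_{-\e}(\ell)}
\]
is close to $1$ and has bounded derivatives. Lift paths of the $u$-plane by $\xi/du(\xi)$. The quantity $K\log|g|-|\ell|$ increases at a rate at least $1/2$ when $u$ moves to the right, and it changes at a bounded rate in any direction.

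The flow of $\xi$ pushes any compact chain into $\Omega$. We can then move its points far to the right, and afterwards to any common level in $\Pi$. This applies both to cycles and to homologies between them. Finally, $J_\kappa$ is the integral of the holomorphic form $e^{\e\ell}(1+\e g)\omega$, and Gronwall's inequality bounds its growth.
\end{proof}

A loop around a component of $E$ gives a deck transformation $\tau$. We orient it so that it adds $2\pi ip$ to $\log g$, with $p\geq1$. It then adds $2\pi ip\beta$ to $\ell$, where $\beta=\beta(\mu)$ is real. Substituting $\log g=w$ and $\ell=\beta w$ in \eqref{eq:u} defines a change of variable
\[
u=(1+\e\beta)w+O(e^{-\re w/2})
\]
on far half-strips, uniformly in $\mu$. It is real on the real axis, and $\tau$ sends the level $w$ to the level $w+2\pi ip$. Hence the function
$\hat J_\kappa(w)=e^{-\e\beta w}J_\kappa(u)=(1+\e e^w)\int_{\kappa(u)}\omega$ satisfies
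\begin{equation}\label{eq:tau}
\hat J_{\tau\kappa}(w)=\hat J_\kappa(w-2\pi ip).
\end{equation}

Let $\zeta_0=\pm i$, or $\zeta_0=1$ and $j=m$, or $\zeta_0=-1$ and $j=0$. We say that $\delta\in\cH_j$ \emph{comes from $E$ in the direction $\zeta_0$} if there is $\kappa\in\cH_\infty$ such that, for $\mu=\mu_0$, $\delta$ is the class of $\kappa(\log t)$ for all $t\in S_j$ with $\re(t/\zeta_0)$ large. Then
\begin{equation}\label{eq:IJ}
I_\delta(t)=e^{-\e t}J_\kappa(\log\psi_\e(t)).
\end{equation}
This holds on compact sets by deformation, and further out by analytic continuation.

\begin{lemma}\label{lem:push}
Let $c$ be a cycle in $f^{-1}(S_j)$, and let $\zeta$ be a continuous function on $c$ with $|\zeta|=1$ and $\re(g/\zeta)>B$. If $\zeta\equiv\pm i$, then the class of $c$ comes from $E$ in the direction $\pm i$. If $j=m$ and $\re\zeta\ge0$, then it comes from $E$ in the direction $1$.
\end{lemma}

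\begin{proof}
A branch of $\log g$ exists on $c$, so $c$ defines a class in $\cH_\infty$. Move each point by its own field $\zeta v$ for a long time $\lambda$. It stays over $S_j$, and $\re(g/\zeta)$ increases at a rate at least $1/2$. Consequently $|\ell|\le C+2c_0\log\lambda$, while $|f-\zeta\lambda|\le C$. So $K\log|g|-|\ell|\to\infty$. Paths of bounded length in the variable $u=\log f$, staying over $S_j$, now bring all points to one level within $\Omega$.
\end{proof}

\section{Variation relations}\label{sec:var}

The next lemma is a form of a classical argument from the proof of the monodromy theorem \cite{A,Cl}. Let $\tilde Y\to Y$ be an abelian covering, and let $\Var=\prod(\tau-1)$ over a finite list of deck transformations. Call an open subset of $Y$ \emph{round} if it carries a circle action whose orbits lift to paths from $z$ to $\tau z$, for some $\tau$ in the list.

\begin{lemma}\label{lem:round}
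Suppose that the projection of a cycle $c\subset\tilde Y$ is covered by an open set $Y_2$ and by round sets $V_a$. Assume that the union of any two intersecting $V_a$ lies in a round set. Assume also that $Y_2$, and all orbits in the $V_a$ that meet $Y_2$, lie in a set $Y_1$. Then $\Var^2c$ is homologous to a cycle over $Y_1$.
\end{lemma}

\begin{proof}
Cut $c$ into arcs, each lying over $Y_2$ or over some $V_a$. For an arc $e$ over $V_a$, the chain $(\tau-1)e$ is homologous to the difference of the lifted orbits at its ends. So $\Var c$ is homologous to a chain over $Y_1$ plus one chain for each cut point $z$ between two round arcs. The latter chain has boundary $\Var z-\Var z=0$ and lies over a single round set. Over a round set the corresponding $\tau$ is homotopic to the identity, so a second application of $\Var$ kills this cycle.
\end{proof}

\begin{proposition}\label{prop:rel}
\begin{enumerate}
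\item[(a)] The operator $\prod(\tau-1)^2$, taken over the components of $E$, annihilates $\cH_\infty$.
\item[(b)] There are $b_1,\dots,b_q\in\Lambda$, with all $b_l(\mu_0)\ne0$, such that $\prod(T^{b_l}-1)\delta$ comes from $E$ in the direction $1$ for every $\delta\in\cH_m$.
\item[(c)] Each module $\cH_j$ is finitely generated. There is a finite sum $A=1-\sum c_\nu T^\nu$, with all $\nu(\mu_0)\ge1$, such that $A\delta$ comes from $E$ in the direction $i$ for every $\delta\in\cH_j$.
\end{enumerate}
The symmetric statements hold for the directions $-1$ and $-i$.
\end{proposition}

\begin{proof}
(a) A coordinate bidisc centered on $E$, with $D$ removed, is round: rotate a coordinate that defines a component of $E$. Cover $E$ by such bidiscs, and then by much smaller ones. Push the cycle into the smaller ones by $\xi$, and apply Lemma~\ref{lem:round} with $Y_1=Y_2=\emptyset$.

(b) Let $Y=\{\re f>x\}\subset X$ with $x$ large, and put
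\begin{align*}
Y_1&=Y\cap\{|g|>2B,\ |\arg g|<3\pi/4\},\\
Y_2&=Y\cap\{|g|>3B,\ |\arg g|<2\pi/3\}.
\end{align*}
Let $D'$ be the union of the components of $D$ which are not in $E$ and along which $\theta$ has a nonzero residue. On $Y\setminus Y_2$ we have $\re g\le C-|g|/2$. Outside a neighborhood of $D'$ we have $\re\ell\le C\log(2+|g|)$. Hence $Y\setminus Y_2$ lies in any prescribed neighborhood of $D'$ once $x$ is large.

Near a point of $D'$, we can absorb the holomorphic terms into a coordinate and write $f=b\log z_2+\varphi(z_1)$, with $b\ne0$ real. If the point lies on $E$, we can also arrange that $g=z_1^{-p}$. The intersection of $Y$ with a coordinate bidisc is round for the rotation of $z_2$. The corresponding period is nonzero at $\mu_0$. This rotation preserves $g$ at points of $E$; elsewhere it changes $g$ by less than $1$ if the bidisc is small.

Cover $D'$ by such bidiscs and then by much smaller ones. By Lemma~\ref{lem:round}, $\Var^2\delta$ is represented over $Y_1$. Apply Lemma~\ref{lem:push}, taking for $\arg\zeta$ the point of $[-\pi/2,\pi/2]$ closest to $\arg g$.

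(c) Fix a real $x\in S_j$. Put $Y=\{\re f=x\}\subset X$ and $Y_+=Y\cap\{\im g\ge2B\}$. By Lemma~\ref{lem:strips}, $\cH_j=H_1(\tilde Y;\Q)$. These sets are definable in the o-minimal structure $\R_{\exp}$. So $Y$ is a finite union of open simplices of a triangulation compatible with $Y_+$ and with the signs of all $\re P_l$ and $\im P_l$. The pair $(Y,Y_+)$ deformation retracts onto a pair $(L,L_+)$ of finite complexes, each point staying in the closure of its simplex \cite[Ch.~8]{D}. This proves finite generation.

Fix lifts of the simplices of $Y$ and of $L$. On each lifted simplex $\im\ell$ is bounded. Hence $\im f\le C+2\pi\nu(\mu_0)$ on the $T^\nu$-translate of a simplex outside $Y_+$.

The flow of $iv$ preserves $Y$, maps $Y_+$ into itself, and increases $\im f$ at unit speed. Follow it for a long time, retract to $L$, and take a cellular approximation. We obtain an endomorphism $\Phi$ of the finite free $\Q[\Lambda]$-complex $C_*(\tilde L,\tilde L_+)$ which is homotopic to the identity. By the preceding inequality, its matrix involves only $T^\nu$ with $\nu(\mu_0)\ge1$. This is the familiar mechanism for the vanishing of Novikov homology \cite{SN}.

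Put $A=\det(1-\Phi|_{C_1})$; it has the required form. Since $\Phi$ induces the identity on homology, the Cayley--Hamilton theorem shows that $A$ annihilates $H_1(\tilde Y,\tilde Y_+)$. Thus $A\delta$ is represented over $Y_+$, and Lemma~\ref{lem:push} applies.
\end{proof}

\section{Proof of Theorem~\ref{doubling}}\label{sec:doubling}

Fix a sequence $\mu_s\to\mu_0$, forms $\eta_s$ of degree at most $n_s$, and a nonprincipal ultrafilter on the indices $s$. All limits and all statements are understood along this ultrafilter, and we omit the index. For nonnegative sequences write $a\preceq b$ if $a\le C^nb$ for some $C$. Write $a\prec b$ if $b\preceq a$ fails. Any two sequences are comparable. The \emph{size} of a piece is the sequence of maxima of $|I_\delta|$ over its disc.

\subsection{Windows and necks}
Consider a local system $\cV$ from Lemma~\ref{lem:local}. Add $t_*$ to $B_\mu$ and, if $t_*$ is real, add the complex conjugates of all its points. We call the resulting set a \emph{cluster}.

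For a cluster with more than one point, take an affine coordinate $z=(t-c)/d$, where $c$ is one of its points and $d$ is its diameter. For a cluster invariant under conjugation, replace $c$ by $\re c$. In this coordinate the cluster converges to a finite set with at least two points. The $z$-plane punctured at this set is a \emph{window}. Points with a common limit form a smaller cluster, and we repeat the construction. We obtain finitely many windows. We call the original $t$-plane the \emph{root}, and we call the root and the windows \emph{sites}.

Each cluster is surrounded by a \emph{neck} $\{r\le|\zeta|\le1\}$, where $\zeta$ is a positive multiple of $t-c$. Its outer boundary is a small circle of fixed radius in the preceding site. Its inner boundary is a large circle of fixed radius in the window of the cluster, and $r\to0$. For a one-point cluster $c$ is that point, $r=0$, and the neck is a punctured disc. When we view a neck from its inner end, we replace $\zeta$ by $r/\zeta$.

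Join the sites by polygonal paths running radially through the necks. This identifies the fibres of $\cV$ with one fixed space. By Lemma~\ref{lem:local}(a), the monodromy of each window and of each neck is then independent of $s$. A \emph{piece of a window} is an element of $\cV$ continued along a fixed path to a closed disc of the window. Its size is defined as before.

\subsection{Systems of cycles}
A \emph{system} at a window is a subspace of $\cV$ invariant under the monodromy of that window. A \emph{system} at the root is a collection of submodules $W_j\subset\cH_j$ closed under continuation: if the class of a piece over one point of a strip lies in the collection, then so do its classes over all points of the strips. In either case it is clear what the pieces of a system are. Systems at a site satisfy the ascending chain condition, by Proposition~\ref{prop:rel}(c) in the case of the root.

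A system is \emph{bounded} if it has a piece of size $\Sigma$ such that all its pieces have size $\preceq\Sigma$.

\begin{lemma}\label{lem:systems}
If a bounded system is generated by finitely many pieces, then one of them has size $\succeq\Sigma$. If a site has an unbounded system, then it has a largest one.
\end{lemma}

\begin{proof}
We use the two-constants theorem: a sequence of holomorphic functions which is $\preceq\Sigma$ on a domain and $\prec\Sigma$ on a disc is $\prec\Sigma$ on every compact subset. If $\Sigma\neq0$, it follows, using also \eqref{eq:shift}, that the pieces of size $\prec\Sigma$ in the given system form a subsystem. This subsystem is proper, so it cannot contain all the generators.

Suppose that the system generated by two systems is bounded. By the first assertion, one of the two contains a piece of maximal size, and so is bounded. Hence two unbounded systems generate an unbounded one. The ascending chain condition finishes the proof.
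\end{proof}

Let $U\subset\cV$ be invariant under the monodromy of a neck. Fix a basis of $U$, and let $\mathbf I$ be the vector of its integrals. Put
\[
h_U(\rho)=\max\{\|\mathbf I\|:\ |\zeta|=\rho,\ 0\le\arg\zeta\le2\pi\}.
\]
We have $\mathbf I=\zeta^G\Psi(\zeta)$, with a fixed matrix $G$ and a single-valued $\Psi$. By the maximum principle, on a fixed annulus $\rho\le|\zeta|\le1$ every branch of $\|\mathbf I\|$ is $\preceq\max(h_U(\rho),h_U(1))$.

\begin{lemma}\label{lem:neck}
Suppose that $h_U(\rho)\succ h_U(1)$ for some fixed $\rho<1$. Then $r>0$ and $h_U(r)\succ h_U(\rho)$. Moreover, $U$ generates an unbounded system at the site at the other end of the neck.
\end{lemma}

\begin{proof}
The logarithm of $\max_{|\zeta|=\mathrm{const}}\|\Psi\|$ is a convex function of $\log(1/|\zeta|)$. For $|\zeta|\le\rho$ its slope is at least $\lambda n$, where $\lambda=\lambda_s\to\infty$. If $r=0$, this contradicts Lemma~\ref{lem:local}(c).

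So $r>0$. Since $\|\zeta^{\pm G}\|\le C|\zeta|^{-C}$, we get $h_U(3r)\ge r^{-\lambda n/2}h_U(\rho)$. Now apply convexity to $r^G\Psi=(\zeta/r)^{-G}\mathbf I$. Its norm is comparable to $\|\mathbf I\|$ for $r\le|\zeta|\le3r$, and it is at most $r^{-C}h_U(\rho)$ for $|\zeta|=\rho$. Its slope for $|\zeta|\le3r$ is therefore at least $\lambda n/3$. Hence
\[
h_U(r)\succ\max_{2r\le\rho'\le3r}h_U(\rho')\succ h_U(\rho).
\]
At the other site, the basis of $U$ thus has strictly smaller sizes on some disc than on another. By Lemma~\ref{lem:systems}, the system it generates is unbounded.
\end{proof}

\subsection{Estimates at infinity}

\begin{lemma}\label{lem:cauchy}
Let $F$ be holomorphic and $O(e^{N\re w})$ on $\{\re w\ge0,\ |\im w|\le b/2\}$, where $N\geq0$. Suppose that $|F|\le\Sigma$ on the vertical side and that
\[
|F(x+ib/2)-F(x-ib/2)|\le\Sigma e^{Nx}\qquad(x\ge0).
\]
Then $|F(x)|\le C\Sigma e^{(N+C)x}$ for $x\ge1$, where $C$ is a locally bounded function of $b>0$.
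\end{lemma}

\begin{proof}
Let $N'$ be the least multiple of $2\pi/b$ that exceeds $N+1$. Apply Cauchy's formula to $e^{-N'w}F(w)$ on the half-strip, with the $ib$-periodic kernel $(2\pi/b)/(e^{2\pi(w-x)/b}-1)$. This kernel is bounded on the boundary, uniformly for $x\ge1$. The two horizontal sides combine into the integral of a function bounded by $C\Sigma e^{-\re w}$. The vertical side contributes at most $C\Sigma$.
\end{proof}

\begin{lemma}\label{lem:infty}
Given $\kappa\in\cH_\infty$ and $y_0$, there are $x_0$ and finitely many pieces of the root system generated by the cycles $\kappa(u)$ such that
\[
|J_\kappa(u)|\le C^n\Sigma\, e^{Cn\re u}\qquad(\re u\ge x_0,\ |\im u|\le y_0),
\]
where $\Sigma$ is the largest size of these pieces.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rel}(a) there is a chain $\kappa_0=\kappa$, $\kappa_l=(\tau_l-1)\kappa_{l-1}$, which ends with zero. The cycles $\kappa_l(u)$ are combinations of translates of continuations of $\kappa(u)$. Take pieces covering them over a box $x_0\le\re u\le x_0+3$, $|\im u|\le y_1$, with $y_1$ large and then $x_0$ large.

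We use descending induction on $l$, on half-strips of decreasing width. An estimate of the stated form is equivalent to one of the same form for $\hat J$ in the coordinate $w$ of $\tau_l$. By \eqref{eq:tau} and Lemmas~\ref{lem:J} and~\ref{lem:cauchy}, the estimate for $\kappa_l$ gives the one for $\kappa_{l-1}$ when $\re w\ge x_0+2$. The remaining points lie in the box.
\end{proof}

Let $x_1$ be large. On any fixed half-strip $\re t\ge x_1$, $|\im t|\le y$, we have $\re\psi_\e(t)\ge x_1/2$ and $|\psi_\e(t)|\le Ce^{\re t}$ for small $\e$. So, by \eqref{eq:IJ}, a class coming from $E$ in the direction $1$ satisfies on each such half-strip
\begin{equation}\label{eq:far}
|I_\delta(t)|\le C^n\Sigma\,e^{Cn\re t}.
\end{equation}

\subsection{Reduction to finitely many necks}
For a root system $W$ and a local system $\cV$, let $U=\cV\cap W$ be the subspace of elements whose pieces near the outer circle belong to $W$. It is invariant under the monodromy of the outer neck.

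\begin{lemma}\label{lem:root}
For each root system $W$ there are finitely many local systems $\cV$ and finitely many pieces of $W$, of largest size $\Sigma$, with the following properties.
\begin{enumerate}
\item[(a)] On each outer neck $h_U(1)\preceq\Sigma$.
\item[(b)] If $h_U(\rho)\preceq\Sigma$ on all these necks for every fixed $\rho$, then $W$ is bounded.
\end{enumerate}
Any prescribed $\cV$ may be included in the list.
\end{lemma}

\begin{proof}
Choose generators of the modules $W_j$. Apply to them Proposition~\ref{prop:rel}(c) in both directions, and Proposition~\ref{prop:rel}(b) if $j=0$ or $m$. We get finitely many classes of $W$ coming from $E$, and we apply Lemma~\ref{lem:infty} to these with $y_0=2\pi$. Choose $x_1$ beyond all the resulting thresholds and beyond the lines $\partial S_j$. Let $y_1$ exceed all the shifts $2\pi|\nu(\mu_0)|$ in the relations.

In the box $|\re t|\le x_1+2$, $|\im t|\le x_1+y_1$ each generator has finitely many singular points. At each of them choose a system $\cV$ containing that generator. Take the following pieces: those from Lemma~\ref{lem:infty}; pieces covering the outer circles for a basis of each $U$; and pieces covering each generator on the part of $\bar S_j$ in the box, outside small discs inside its outer circles. Then (a) holds.

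Assume the hypothesis of (b). Say that $\delta\in W_j$ is \emph{controlled} at $t\in\bar S_j$ if it extends to a piece of size $\preceq\Sigma$ around $t$. Every generator is controlled at its nonsingular points in the box. Above the box, Proposition~\ref{prop:rel}(c) gives
\[
I_\delta(t)=\sum c_\nu I_\delta(t-2\pi i\nu)+I_{A\delta}(t).
\]
The terms of the sum are taken at heights lower by at least $\pi$, and the last term is controlled by Lemma~\ref{lem:infty}. We argue by induction on the height, and symmetrically below the box. Each generator is then controlled in the band $|\re t|\le x_1+2$ outside a closed discrete set. By \eqref{eq:shift}, the same is true of every element of $W_j$.

Now take any piece of $W$ over a disc in the open band. Enlarge the disc slightly, so that its boundary avoids the exceptional points of the finitely many classes involved. By compactness and the maximum principle, the piece has size $\preceq\Sigma$.

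Next let $\delta$ be a generator of $W_m$, and put $\delta_0=\delta$, $\delta_l=(T^{b_l}-1)\delta_{l-1}$. The last class $\delta_q$ satisfies \eqref{eq:far} on all half-strips $\re t\ge x_1$ of bounded width. All $\delta_l$ are controlled for $x_1\le\re t\le x_1+1$. The numbers $b_l(\mu)$ stay away from zero. So Lemmas~\ref{lem:strips}(c) and~\ref{lem:cauchy} give \eqref{eq:far} successively for $\delta_{q-1},\dots,\delta_0$. The same argument applies to $W_0$.

Thus every class of $W_j$ is controlled on all of $\bar S_j$ outside a closed discrete set. The maximum principle again shows that all pieces of $W$ have size $\preceq\Sigma$.
\end{proof}

\subsection{Conclusion}

\begin{proposition}\label{prop:bounded}
Every system, at the root or at any window, is bounded.
\end{proposition}

\begin{proof}
Let $W$ be the largest unbounded root system, or zero if there is none. Apply Lemma~\ref{lem:root}, including any prescribed $\cV$, and call the resulting size $\Sigma_{\rm root}$. We now have finitely many sites.

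At each window $a$, let $W_a$ be the largest unbounded system, or zero. Let $\Sigma_a$ be the largest size of finitely many pieces which cover a basis of $W_a$ over the whole part of the window between its necks, including the boundary circles.

Suppose that some site has an unbounded system. Among such sites choose $a$ with $\Sigma_a$ maximal. We claim that some neck at $a$ satisfies
\[
h_U(\rho)\succ\Sigma_a\succeq h_U(1)
\]
for a fixed $\rho$, where $U=\cV\cap W$ at the root and $U=W_a$ at a window. At the root this is Lemma~\ref{lem:root}. At a window, the monodromy acts on $W_a$ by fixed matrices, and every disc is contained in the covered part together with fixed annuli of the necks. So $W_a$ would be bounded if there were no such neck.

By Lemma~\ref{lem:neck}, the neck leads to a site $a'$ at which $U$ generates an unbounded system. This system lies in the largest one. Hence $U\subset W_{a'}$, or $U\subset\cV\cap W$ if $a'$ is the root. The circle $|\zeta|=r$ is covered by the pieces defining $\Sigma_{a'}$, so
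\[
\Sigma_{a'}\succeq h_U(r)\succ h_U(\rho)\succ\Sigma_a .
\]
This contradicts the choice of $a$.
\end{proof}

Apply Proposition~\ref{prop:bounded} and Lemma~\ref{lem:systems} to the system generated by a single piece. Its restriction to any smaller disc generates the same system, so the two sizes are equivalent. The sequence $(\mu_s,\eta_s)$ was arbitrary, and Theorem~\ref{doubling} follows. \qed

We shall use the standard consequence of doubling and Jensen's formula (see \cite{IY}):

\medskip\noindent
$(*)$ \emph{Continue a fixed class over a fixed compact set at any site. Unless its integral vanishes identically, the number of its zeros there is at most $Cn$. So is the variation of its argument along any segment or circle in that set which avoids the zeros.}
\medskip

This also holds in the coordinates $\log\zeta$ and $w$, which converge to fixed local coordinates.

\section{Proof of Theorem~\ref{main}}\label{sec:end}

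For a function on a real interval, let $\mathcal Z(F)$ be the number of its isolated zeros, counted with multiplicity.

\begin{lemma}[Petrov's trick]\label{lem:petrov}
Let $F\not\equiv0$ be holomorphic on $\{0\le\re w\le L,\ |\im w|\le b\}$, real on the real axis, and nonzero on the vertical sides. Put
\[
F_1(w)=\frac{F(w+ib)-F(w-ib)}{2i}.
\]
On $[0,L]$ we have
\[
\mathcal Z(F)\le\mathcal Z(F_1)+1+\frac{V_0+V_L}{2\pi},
\]
where $V_0$ and $V_L$ are the variations of $\arg F$ along the vertical sides. If $L=\infty$ and $F=O(e^{N\re w})$, the inequality holds with $V_L=2b(N+1)$.
\end{lemma}

\begin{proof}
Apply the argument principle to the rectangle. Indent it inwards at any zeros on the horizontal sides; the indentations contribute negatively. On these sides $\im F=\pm F_1$, so each contributes at most $\pi(\mathcal Z(F_1)+1)$. This remains true if $F_1\equiv0$.

Now let $L=\infty$. By the Cauchy--Riemann equations, the increment of $\arg F$ upwards along $\re w=x$ equals
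\[
\frac{d}{dx}\int_{-b}^b\log|F(x+iy)|\,dy .
\]
The integral is continuous in $x$ and is at most $2bNx+\mathrm{const}$. So its derivative is at most $2b(N+1)$ for arbitrarily large $x$. Use the rectangles ending at such $x$.
\end{proof}

In the applications, zeros on a vertical side are avoided by moving the side slightly outwards.

Suppose that Theorem~\ref{main} is false. Then there is a sequence as in Section~\ref{sec:doubling} with $\mathcal Z(I_{\mu_s})/n_s\to\infty$. We bound the zeros to the right of a fixed point of the nest lying in an open strip. The left side is symmetric: change the signs of $R$, $\e$ and all $a_j$.

\subsection{Bounded values of $t$}
On a compact interval in a strip, $I_\mu$ is the integral over a fixed class. It has at most $Cn$ zeros there by $(*)$. At the next real point $t_*$ of a line $\partial S_j$, take a local system $\cV$ containing this class. The real diameter of $\Delta$ is covered by finitely many sets of three kinds: compact parts of sites, radial segments of necks with real centers, and real points of the cluster.

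On each of these segments which meets the interval of the nest, $I_\mu$ continues as the integral over a class of $\cV$. Indeed, we can follow the real axis, with small detours around the points of the cluster, where $I_\mu$ is analytic. This path is polygonal with a bounded number of vertices. By Lemma~\ref{lem:local}(a), the class is independent of $s$. Its integral is real on the whole segment.

The compact parts of sites contribute at most $Cn$ zeros by $(*)$. If a point of the cluster lies in the interval of the nest, then $I_\mu$ extends holomorphically to the disc bounded by its neck. Its multiplicity at this point is at most $Cn$, by the argument principle and $(*)$.

On a neck, Lemma~\ref{lem:local}(b) gives $(\sigma^p-1)^q=0$ for the monodromy $\sigma$, with fixed $p,q$. Apply Lemma~\ref{lem:petrov} $q$ times in the coordinate $-\log(\pm\zeta)$, with $b=2\pi p$. Each step applies $\sigma^p-\sigma^{-p}$ to the class, up to a constant factor, so the last function is zero. Each boundary term is at most $Cn$, by $(*)$ at the adjacent sites or by Lemma~\ref{lem:local}(c). Thus the neck contributes at most $Cn$ zeros.

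If the nest continues beyond $\Delta$, then $I_\mu$ is given there by a class of $\cH_{j+1}$ which is again independent of $s$. After finitely many steps the nest has ended, or we have reached $S_m$ with a fixed class $\delta$.

\subsection{Large values of $t$}
Apply Lemma~\ref{lem:petrov} on a half-line $t\ge x_1$, successively with $b=2\pi|b_l(\mu)|$, where the $b_l$ are those of Proposition~\ref{prop:rel}(b). By Lemma~\ref{lem:strips}(c) and $(*)$, each step costs at most $Cn$ zeros. The resulting real function is a constant multiple of the integral over
\[
\prod_l(T^{b_l}-T^{-b_l})\,\delta .
\]
Since $T^b-T^{-b}$ is divisible by $T^b-1$, this class comes from $E$ in the direction $1$. By \eqref{eq:IJ}, it remains to count the zeros of some $J_\kappa$ on a far real half-line. Up to a constant factor, $J_\kappa$ is real there.

For a component of $E$, pass to the coordinate $w$ and the function $\hat J_\kappa$. This preserves the real axis and the zeros. Apply Lemma~\ref{lem:petrov} with $b=2\pi p$. By \eqref{eq:tau}, this replaces $\kappa$ by $(\tau^{-1}-\tau)\kappa$, up to a constant factor. By Lemma~\ref{lem:J} and $(*)$, it costs at most $Cn$ zeros. Do this twice for each component of $E$. By Proposition~\ref{prop:rel}(a), the final function is zero.

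Altogether $\mathcal Z(I_{\mu_s})\le Cn_s$, which is a contradiction. \qed

\section{Proof of Theorem~\ref{lower}}

Let $A\subset\R^2$ be the compact annulus swept by the ovals $\gamma_{\mu_0}(t)$, $t_1\le t\le t_2$. The function $f$ is holomorphic and bounded in a complex neighborhood $U$ of $A$. Compact subsets of $\R^2$ are polynomially convex. So the Bernstein--Walsh--Siciak theorem \cite{Si} gives $C$ and $\rho<1$ such that every bounded holomorphic function $F$ on $U$ is approximated on $A$, within $C\rho^d\sup_U|F|$, by a polynomial of degree $d$.

Take $F=\cos(qf)$, for which $\sup_U|F|\le e^{Cq}$. For any fixed $\lambda>0$ and all large $q$, we obtain a real polynomial $p$ of degree at most $Cq$ with $|p-\cos(qf)|\le\lambda$ on $A$. For $\eta=Mp\,x\,dy$ we have
\[
\Bigl|I_{\mu_0}(t)-\cos(qt)\int_{\gamma_{\mu_0}(t)}x\,dy\Bigr|\le C\lambda .
\]
The last integral is, up to a fixed sign, the area enclosed by the oval, so it is bounded away from zero. For small $\lambda$, the integral $I_{\mu_0}$ therefore changes sign at least $q(t_2-t_1)/\pi-2$ times. Choosing $q$ proportional to $n$ proves the theorem. \qed

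\end{document}
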